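\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\EQ}{\mathbf{E}_{\mathbf{Q}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Finitely many cities for directed polymers]{Very strong disorder implies localization in finitely many cities for directed polymers in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the directed polymer with Gaussian steps in a Gaussian environment, in any dimension $d$, under very strong disorder. We show that almost surely, for \emph{all} large $n$, the polymer of length $n$ is confined at each instant to at most $C/\eps$ balls of radius $n^\eps$, up to a stretched exponentially small mass. The order $1/\eps$ is optimal: infinitely often, the endpoint is evenly shared between $c/\eps$ distant regions. The constants depend only on $d$.
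\end{abstract}

\maketitle

\section{Introduction}

Let $\omega=(\omega_n)_{n\ge0}$ be the random walk on $\R^d$ with standard Gaussian steps, started from $0$, with law $\PP$ and expectation $\E$. The \emph{environment} is the sequence of fields
\[
g_k(x)=\int\varphi(x-y)\,\mathcal W_k(dy),\qquad k\ge1,\ x\in\R^d .
\]
Here the $\mathcal W_k$ are independent white noises on $\R^d$, and $\varphi$ is smooth, supported in the unit ball, with $\int\varphi^2=1$. We write $\bP$, $\bE$ and $(\cG_n)$ for the law, the expectation and the filtration of the noises. For $\beta>0$ the \emph{polymer measure} is the probability
\[
\mu_n(d\omega)=\frac1{Z_n}e^{\beta H_n(\omega)-n\beta^2/2}\,\PP(d\omega),\qquad H_n(\omega)=\sum_{k=1}^ng_k(\omega_k).
\]
There is \emph{strong disorder} if the \emph{partition function} $Z_n$ tends to $0$, and \emph{very strong disorder} if the \emph{free energy}
\[
p(\beta)=\lim_{n\to\infty}\frac1n\bE\log Z_n=\sup_n\frac1n\bE\log Z_n\in[-\beta^2/2,0]
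\]
is negative. The latter holds in every dimension when $\beta$ is large.

\smallskip
For the lattice model in continuous time, Carmona and Hu~\cite{CH} proved that strong disorder implies \emph{strong localization}:
\[
\limsup_{t\to\infty}\ \sup_x\mu_t(\omega(t)=x)>0\quad a.s.
\]
They also conjectured that strong and very strong disorder coincide, which Junk and Lacoin~\cite{JL} proved for lattice walks in discrete time.

Localization has since been sharpened in several ways. On average over time, the endpoint distribution is carried by regions of bounded size and macroscopic mass: see Vargas~\cite{V}, Bates--Chatterjee~\cite{BC} and, in continuous space, Bakhtin--Seo~\cite{BS}. For two solvable models in $d=1$ there is a single favourite region with high probability (Comets--Nguyen~\cite{CN}, Das--Zhu~\cite{DZ}). With high probability the whole path has positive overlap with one of finitely many paths (Bates~\cite{Ba}, Li--Sun--Wei--Zhang~\cite{LSWZ}).

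These results describe some times, or typical times. They leave open how far the polymer can spread at exceptional times. For a heavy-tailed potential which does not depend on time, the answer is the \emph{two cities theorem} of K\"onig, Lacoin, M\"orters and Sidorova~\cite{KLMS} (see also~\cite{CCP}): almost surely, two sites carry the mass at all large times. We prove a counterpart for directed polymers.

\begin{theorem}\label{main}
There are constants $c,C>0$, depending only on $d$, such that the following holds whenever $p(\beta)<0$ and $\eps\in(0,1)$.
\begin{itemize}
\item[(i)] Almost surely, for all large $n$, there are sets $\mathcal C_{n,1},\dots,\mathcal C_{n,n}\subset\R^d$, of at most $C/\eps$ points each, such that
\[
\mu_n\big(\operatorname{dist}(\omega_t,\mathcal C_{n,t})\le n^\eps\ \text{ for all }1\le t\le n\big)\ge1-\exp(-n^{c\eps}).
\]
\item[(ii)] Let $2\le k\le c/\eps$. Almost surely, along a sequence $n\to\infty$, there are $k$ balls at mutual distances larger than $2n^\eps$, each of which contains $\omega_n$ with $\mu_n$-probability $1/k+o(1)$.
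\end{itemize}
\end{theorem}

In particular, on polynomial scales the $\limsup$ in strong localization can be replaced by a $\liminf$, whose order of magnitude does not depend on the temperature.

\begin{corollary}
If $p(\beta)<0$, then for every $\eps\in(0,1)$,
\[
c\,\eps\le\liminf_{n\to\infty}\ \sup_x\mu_n(|\omega_n-x|\le n^\eps)\le C\eps\quad a.s.,
\]
where $c,C>0$ depend only on $d$.
\end{corollary}

The closest results for time-dependent environments concern the KPZ fixed point, the scaling limit in $d=1$. Corwin, Hammond, Hegde and Matetski~\cite{CHHM} and Dauvergne~\cite{D} determined the dimensions of the sets of times at which it has several maximizers. Their arguments rest on its Brownian structure, for which no substitute is known when $d\ge2$.

Our proof uses the Gaussian law of both the steps and the environment, and does not cover lattice walks. We assume very strong disorder, since we have not transferred the theorem of~\cite{JL} to the present model.

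\medskip
The paper is organized as follows. Section~2 collects estimates on the partition function and on the growth rate $\lambda(m)$ of the $m$-th moment of $Z_ne^{-np(\beta)}$. In Section~3 we show that the path and the environment seen from the path have a log-concave joint law. This is used in Section~4 to bound $\lambda(m)$ from below by a power of $m$. In Section~5 we deduce that the free energy of a time slab is polynomially spread out, whatever the boundary conditions. This plays the role of Wegner's estimate~\cite{W} for random Schr\"odinger operators. It implies that each additional city has a polynomial cost, and Theorem~\ref{main} is proved in Section~6.

\section{The partition function}

From now on $p(\beta)<0$. Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. The constants $C_\beta$, and the thresholds implicit in ``$n$ large'' or ``$m$ small'', may depend on all the parameters.

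Put $b=\beta^2/2+p(\beta)\in[0,\beta^2/2]$ and, for a set $A$ of paths,
\[
W_n(A)=\E\big[e^{\beta H_n-nb}\un_A\big],\qquad W_n=Z_ne^{-np(\beta)} .
\]
Thus $\bE\log W_n\le0$ and $\bE\log W_n=o(n)$. We write $W^x_{t,n}$ for the same quantity when the walk starts from $x$ at time $t$ and collects $g_{t+1},\dots,g_n$, and we let $W_n^x=W^x_{0,n}$. For $z=(x,y)\in\R^{2d}$ set
\[
B_n(z)=\E\Big[\exp\sum_{k=1}^{n-1}(\beta g_k(\omega_k)-b)\,\Big|\,\omega_0=x,\ \omega_n=y\Big],\qquad V_n(z)=q_n(y-x)B_n(z),
\]
where $q_n$ is the density of $\omega_n$. We abbreviate $B_n=B_n(0,0)$ and $V_n=V_n(0,0)\le B_n$. Three general facts will be used throughout.

\smallskip
\emph{Gaussian inequalities.} The logarithm $F$ of any of these partition functions is a convex and $\beta\sqrt n$-Lipschitz function of the noise. Gaussian concentration and the Gaussian Poincar\'e inequality therefore apply to $F$. So does the following result of Chen~\cite[Theorem~1]{Ch}: if $F$ is a convex function of a Gaussian vector and has exponential moments, then
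\begin{equation}\label{chen}
m\mapsto m^{-1}\log\bE e^{mF}\ \text{ is convex,}
\end{equation}
the value at $m=0$ being $\bE F$. (For white noise, condition on finitely many coordinates and pass to the limit.)

\emph{Shear invariance.} For any deterministic sequence $(a_k)$, the fields $g_k(\cdot+a_k)$ have the same joint law as the $g_k$. Hence $B_n(\cdot)$ is stationary on $\R^{2d}$. Moreover, for $t\le n$, the variable $\E[e^{\beta H_n-nb+\theta\cdot\omega_t}]$ has the law of $e^{t|\theta|^2/2}W_n$. Optimizing over $\theta$ in each coordinate direction gives, for $m\in(0,1]$,
\begin{equation}\label{tail}
\bE\big[W_n(|\omega_t|>u)^m\big]\le2d\,e^{-mu^2/(2dn)}\,\bE W_n^m .
\end{equation}

\emph{Semiconvexity.} Expanding the densities of the first and last steps shows that $\log B_n(z)+|z|^2$ and $\log V_n(z)+|z|^2$ are convex. So is $\log W_n^x(A)+|x|^2$, if $A$ depends only on $\omega_1,\dots,\omega_n$. This has two consequences on a unit cube. Each of these logarithms is at most $C$ plus its maximum over the vertices. Its average under any probability on the cube is at least its value at the barycentre, minus $C$.

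\smallskip
For $m\in(0,1]$ let $K_n(m)=\log\bE W_n^m$. Jensen's inequality gives
\begin{gather}
\bE[(W_{t+n}/W_t)^m\mid\cG_t]\ge e^{K_n(m)},\label{jensen1}\\
\bE W_n^m\ge e^{-mb}\,\bE B_n^m,\qquad \bE\log W_n\ge\bE\log B_n-b.\label{jensen2}
\end{gather}
By~\eqref{jensen1}, $K_n(m)$ is superadditive, and we define
\[
\lambda(m)=\lim_n\frac{K_n(m)}n=\sup_n\frac{K_n(m)}n .
\]
This function is convex, and $0\le\lambda(m)\le\beta^2m^2/2$ by Jensen's inequality and concentration. It is therefore continuous and nondecreasing on $(0,1)$. Since it is lower semicontinuous and $\lambda(1)=-p(\beta)>0$, it is positive at some point of $(0,1)$.

The cost of fixing the endpoints is measured by
\[
D_n=\beta^2+\max_{1\le k\le n}(-\bE\log V_k).
\]
By~\eqref{jensen2},
\begin{equation}\label{Dn}
D_n\ge\tfrac12\beta^2+\tfrac d2\log n,\qquad \bE\log W_k\ge-D_n\quad(k\le n).
\end{equation}
The next proposition is a coarse-grained form of the fractional moment bound of Comets and Vargas~\cite{CV}. Its part (c) is in the spirit of~\cite{AZ}.

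\begin{proposition}\label{glue}
Let $m\in(0,1]$, let $\tau\ge1$ be an integer, and let $L=\sqrt{\tau/m}$.
\begin{itemize}
\item[(a)] For $\rho\ge L$,
\[
\log\bE\sup_{|x|\le\rho}(W_n^x)^m\le(n+\tau)\lambda(m)+mD_\tau+d\log(\rho/L)+C .
\]
\item[(b)] For $n\ge3\tau$,
\[
\log\bE V_n^m\ge(n-2\tau)\lambda(m)-3mD_\tau-\tfrac d2\log(n/\tau)-C .
\]
\item[(c)] For $3\le\tau\le n$,
\[
D_n\le9D_\tau+\frac Cm\big(1+\log(n/\tau)+n\lambda(m)\big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
For $u\in L\mathbb Z^d$ let $I_u=u+[0,L]^d$.

(a) Let $x^*$ maximize $W^x_{\tau,\tau+n}$ over $I_0$. In
\[
W_{\tau+n}=\int V_\tau(0,x)\,e^{\beta g_\tau(x)-b}\,W^x_{\tau,\tau+n}\,dx
\]
keep only the unit cube centred at $x^*$. On this cube,
\[
\bE\log V_\tau(0,x)-b\ge-D_\tau-\frac{|x|^2}{2\tau}\ge-D_\tau-\frac Cm .
\]
By Jensen's inequality and semiconvexity, the conditional mean of $\log W_{\tau+n}$ given $(g_k)_{k>\tau}$ is at least $\log W^{x^*}_{\tau,\tau+n}-D_\tau-C/m$. Hence
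\[
\bE\sup_{x\in I_0}(W_n^x)^m\le Ce^{mD_\tau}\,\bE W_{n+\tau}^m ,
\]
and we cover the ball by translates of $I_0$.

(b) Let $k=n-2\tau$. The same gluing, done at both ends, gives
\[
\bE\sup_{I_0\times I_u}V_k(\cdot)^m\le Ce^{2mD_\tau}\,\bE V_n(0,u)^m=Ce^{2mD_\tau}e^{-m|u|^2/(2n)}\,\bE V_n^m .
\]
Decompose $W_{jk}$ according to the cubes visited at times $k,2k,\dots,jk$, and use $(\sum a_i)^m\le\sum a_i^m$. Letting $j\to\infty$, we get
\[
e^{k\lambda(m)}\le\bE\Big[\Big(\int_{I_0}e^{\beta g_1(x)-b}dx\Big)^m\Big]\sum_u\bE\sup_{I_0\times I_u}V_k(\cdot)^m .
\]
By~\eqref{Dn}, the first factor is at most $(L^de^{\beta^2/2})^m\le Ce^{mD_\tau}$. Finally, $\sum_ue^{-m|u|^2/(2n)}\le C(n/\tau)^{d/2}$.

(c) Let $3\le k\le n$ and $\Psi(m)=m^{-1}\log\bE V_k^m$. By~\eqref{chen}, $\bE\log V_k\ge2\Psi(m/2)-\Psi(m)$. By~\eqref{jensen2}, $\Psi(m)\le b+n\lambda(m)/m$. We bound $\Psi(m/2)$ by (b), with $\min(\tau,\lfloor k/3\rfloor)$ in place of $\tau$, and use $\beta^2+b\le3D_\tau$.
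\end{proof}

Taking $\tau=3$ and $m=n^{-1/2}$ in (c), and $\tau=1$ in (b), we obtain for $n\ge3$
\begin{equation}\label{crude}
D_n\le C_\beta\sqrt n\log n,\qquad\bE B_n^m\ge C_\beta^{-1}n^{-d/2}e^{n\lambda(m)} .
\end{equation}

\section{Log-concavity for the polymer measure}

Let $G$ be an independent Gumbel variable, with density $\exp(-u-e^{-u})$. For $m<1$ we have $\bE e^{mG}=\Gamma(1-m)$. Adding $G$ to a free energy is the classical way to turn it into a maximum. We use this device in two settings.

In the first, $w$ is a compactly supported probability on $\R^{2d}$ and $s\ge2$. We put
\[
B_w=\int B_s(z)\,w(dz),\qquad\Pi_z(a)=\bE\Big[\frac{B_s(z)}{B_w}\,\un_{(\log B_w+G\ge a)}\Big].
\]

In the second, we fix $m\in(0,1)$ and $t\le n$. Sample the environment under $\bP$, then $\omega$ under $\mu_n$, and $G$ independently. Let $\bQ$ be the probability obtained by reweighting this joint law proportionally to $(W_ne^G)^m$. Put
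\[
M_j=\bE[W_n^m\mid\cG_j],\qquad U(x)=W^x_{t,n},
\]
and for $0\le\tau\le t$,
\begin{equation}\label{X}
X_\tau=m\big(\log W_n+G-\log U(\omega_t)\big)-\log M_{t-\tau}+K_{n-t}(m).
\end{equation}
This variable compares the weight collected by the polymer up to time $t$ with the prediction made at time $t-\tau$.

\begin{proposition}\label{logconc}
The functions $a\mapsto\bQ(X_\tau\ge a)$ and $a\mapsto\Pi_z(a)$ are log-concave.
\end{proposition}

\begin{proof}
Let $\xi_k=\omega_k-\omega_{k-1}$ and $\tilde g_k=g_k(\omega_k+\cdot)$. Under $\bP\otimes\PP$, the field $\tilde g$ has the law of $g$ and is independent of $\xi$. The function
\[
S_{i,j}=\sum_{i<k\le j}\big(\beta\tilde g_k(0)-b-\tfrac12|\xi_k|^2\big)
\]
is concave in $(\tilde g,\xi)$. Write a generic path as $\omega+\eta$, with $\eta_0=0$ and $\dot\eta_k=\eta_k-\eta_{k-1}$. Then $\log W_n=S_{0,n}+R$, where
\[
R=\log\int\exp\sum_{k=1}^n\Big(\beta\tilde g_k(\eta_k)-\beta\tilde g_k(0)-\xi_k\cdot\dot\eta_k-\tfrac12|\dot\eta_k|^2\Big)\frac{d\eta}{(2\pi)^{nd/2}} .
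\]
The exponent is affine in $(\tilde g,\xi)$, so $R$ is convex. In the same way,
\[
\log U(\omega_t)=S_{t,n}+R',\qquad\log M_{t-\tau}=mS_{0,t-\tau}+R'',
\]
with $R'$ and $R''$ convex. For $R''$, note that $M_j$ is the mean of
\[
\Big(\int W_j(\omega_j\in dx)\,U'(x)\Big)^m
\]
over an independent stationary field $U'$. This field can be recentred at $\omega_j$, and positive powers and mixtures of log-convex functions are log-convex.

Now put $v=G+R$, so that $\log W_n+G=S_{0,n}+v$. Under $\bQ$, the law of $(\tilde g,\xi,v)$ is proportional to
\[
\exp\big(mS_{0,n}-(1-m)v-e^{R-v}\big)\,\bP(d\tilde g)\,d\xi\,dv .
\]
The density is log-concave. Moreover
\[
X_\tau=mS_{t-\tau,t}+mv-mR'-R''+K_{n-t}(m)
\]
is concave, so $\{X_\tau\ge a\}$ is a convex set in $(\tilde g,\xi,v,a)$. Pr\'ekopa's theorem~\cite{P} states that integrating a log-concave function in some of its variables gives a log-concave function of the others. By Borell~\cite{Bo}, this also holds for integration against a Gaussian measure in infinite dimension. The first assertion follows.

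For $\Pi_z$, let $\omega$ be the bridge with endpoints $z=(x,y)$, so that $\xi$ ranges over the affine space $\{\sum\xi_k=y-x\}$. As above, $\log B_w=S+R$ with $R$ convex and
\[
S=\sum_{k=1}^{s-1}(\beta\tilde g_k(0)-b)-\frac12\sum_{k=1}^s|\xi_k|^2 .
\]
The only change is that $(\eta_0,\eta_s)$ is also integrated, against a measure that depends only on $w$ and $z$. Then $\Pi_z(a)$ is proportional to
\[
\int\un_{(S+v\ge a)}\exp(-v-e^{R-v})\,\bP(d\tilde g)\,d\xi\,dv ,
\]
and Pr\'ekopa's theorem applies again.
\end{proof}

Under log-concavity, one large exponential moment forces slow decay at all lower levels.

\begin{lemma}\label{slope}
Let $\Pi:\R\to[0,\Lambda]$ be nonincreasing and log-concave. Let $\theta>0$ and $a_0\in\R$ satisfy $\int\theta e^{\theta a}\Pi(a)\,da>2\Lambda e^{\theta a_0}$. Then
\[
\Pi(a+u)\ge e^{-2\theta u}\,\Pi(a)\qquad\text{whenever }a\le a+u\le a_0 .
\]
\end{lemma}

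\begin{proof}
Otherwise concavity of $\log\Pi$ gives $\Pi(a)\le\Lambda e^{-2\theta(a-a_0)}$ for all $a\ge a_0$. The integrals over $(-\infty,a_0]$ and $[a_0,\infty)$ are then both at most $\Lambda e^{\theta a_0}$.
\end{proof}

\section{Fractional moments}

Let $T(m)=\lceil1/\lambda(m)\rceil$.

\begin{theorem}\label{doubling}
For all small $m>0$, we have $\lambda(m)>0$ and
\[
\lambda(2m)\le C\lambda(m),\qquad D_{T(m)}\le C/m .
\]
In particular there is $\gamma=\gamma(d)\ge2$ such that $\lambda(m)\ge m^\gamma$ for all small $m$.
\end{theorem}

The proof is an induction on scales, with the following step.

\begin{proposition}\label{step}
Let $A_0\ge1$ and $\bar m<1$. There is $\kappa_0=\kappa_0(d,A_0,\bar m)\ge1$ with the following property. If $m_1\le\bar m$, $0<\lambda(m_1)\le1/3$, $\kappa\ge\kappa_0$ and $m_1D_{T(m_1)}\le A_0\kappa$, then
\[
\lambda(m_1/20)\ge e^{-\kappa}\lambda(m_1).
\]
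\end{proposition}

\begin{proof}[Proof of Theorem~\ref{doubling}]
Choose $m_0<1$ with $0<\lambda(m_0)\le1/3$. Put $m_k=20^{-k}m_0$ and $Y_k=m_kD_{T(m_k)}$. Apply Proposition~\ref{step} successively at $m_k$, with $\kappa_k=\max(\kappa_0,Y_k/A_0)$. We take $\bar m=m_0$ for $k=0$, and $\bar m=1/2$ afterwards. Proposition~\ref{glue}(c) gives
\[
Y_{k+1}\le\tfrac9{20}Y_k+C_1\kappa_k,
\]
with $C_1\ge1$ depending only on $d$. With $A_0=20C_1$ this becomes $Y_{k+1}\le Y_k/2+C_1\kappa_0$. So $Y_k$ and $\kappa_k$ are eventually bounded by a constant depending only on $d$. We conclude by the monotonicity of $\lambda(m)$ and of $D_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
In this proof $c$ and $C$ may depend on $d$, $A_0$ and $\bar m$, and $\kappa$ is large in terms of these only.

Assume that $\lambda(m_1/20)<e^{-\kappa}\lambda(m_1)$. We shall find an exponent $m$ for which the martingale $M_j$ moves slowly, although slightly higher moments grow very fast. By log-concavity, $X_0$ then reaches heights of order $\kappa$ with probability at least $\kappa^{-C}$. This will contradict an exponential bound on its tail.

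Let $m_*$ be the largest point of $[m_1/20,m_1]$ at which
\[
\lambda(m_*)=\lambda(m_1)\exp\Big(-\kappa+\frac{\kappa m_*}{2m_1}\Big).
\]
It exists by continuity, and $\lambda$ lies above this exponential curve on $[m_*,m_1]$. We set
\[
\tau_1=T(m_1),\qquad n=T(m_*),\qquad m=(1-1/\kappa)m_* .
\]
Then $e^{\kappa/2}/2\le n/\tau_1\le2e^\kappa$ and $1\le n\lambda(m_*)\le2$. Proposition~\ref{glue}(c), with the exponent $m_*$, gives $m_1D_n\le C\kappa$. Hence
\begin{equation}\label{K}
m_1\bE\log W_j\ge-C\kappa,\qquad-C\kappa\le K_j(m)\le2\qquad(j\le n).
\end{equation}
We use the measure $\bQ$ of Section~3 with these values of $m$ and $n$.

\medskip
\noindent{\bf Claim 1.} One can choose $t\in[n/2,n]$ so that, for all $\tau\le t$,
\[
\bQ(|X_\tau-X_0|>1)\le C\kappa^2\tau/n .
\]

On $\cG_j$, the density of $\bQ$ is $M_j/M_0$. The numbers $h_j=\EQ\log(M_j/M_{j-1})$ are therefore nonnegative. By convexity of $K_n$ and~\eqref{K},
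\[
\sum_{j=1}^nh_j=mK_n'(m)-K_n(m)\le m\frac{K_n(m_*)-K_n(m)}{m_*-m}-K_n(m)\le C_2\kappa^2 .
\]
Let $t$ minimize $\sum_{j\le t}h_j-2C_2\kappa^2t/n$ over $\{0,\dots,n\}$. Comparison with $n$ gives $t\ge n/2$. Comparison with $t-\tau$ shows that
\[
\zeta=X_\tau-X_0=\log(M_t/M_{t-\tau})
\]
has $\bQ$-mean at most $2C_2\kappa^2\tau/n$. Since $\EQ e^{-\zeta}=1$, this mean equals $\EQ[\zeta+e^{-\zeta}-1]$, which is at least $e^{-1}\bQ(|\zeta|>1)$. The claim follows.

\medskip
Before the next claim we confine $\omega_t$ to a ball. Let
\[
\rho=e^\kappa\sqrt{n/m},\qquad U_*=\max\Big(1,\ \sup_{|x|\le\rho}U(x)\Big).
\]
Use Proposition~\ref{glue}(a) with $\tau_1$, and~\eqref{tail} together with $n\lambda(m_1)\le2e^\kappa$. They give, for all $m'\in[m,m_1]$,
\begin{equation}\label{ball}
\bE U_*^m\le e^{C\kappa},\qquad\bE\big[W_n^{m'}\mu_n(|\omega_t|>\rho)\big]\le\exp(-e^\kappa).
\end{equation}

\medskip
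\noindent{\bf Claim 2.} $\bQ(X_0\ge-C\kappa)\ge1/2$, and $\bQ(X_0\ge a)\le Ce^{-ca}$ for $a\ge0$.

\smallskip
We have $X_0=mG+K_{n-t}(m)-\log\big(M_tU(\omega_t)^m/W_n^m\big)$. As $M_t$ and $U_*$ are independent under $\bP$,
\[
\EQ\Big[\frac{M_tU(\omega_t)^m}{W_n^m}\un_{(|\omega_t|\le\rho)}\Big]\le\frac{\bE[M_tU_*^m]}{\bE W_n^m}=\bE U_*^m\le e^{C\kappa}.
\]
By~\eqref{K} and~\eqref{ball}, $\bQ(|\omega_t|>\rho)\le1/10$. Under $\bQ$, the variable $G$ is stochastically larger than a Gumbel variable. The first bound now follows from Markov's inequality and~\eqref{K}.

For the second, \eqref{jensen1} gives $M_t\ge W_t^me^{K_{n-t}(m)}$, so that
\[
X_0\le m\Big(G+\log\frac{W_n}{W_tU(\omega_t)}\Big).
\]
The ratio $W_n/(W_tU(\omega_t))$ has mean $1$ under $\mu_n$, and $\bQ(G\ge u)\le Ce^{-(1-\bar m)u}$. This proves the claim.

\medskip
\noindent{\bf Claim 3.} Let $20\log\kappa\le\ell\le\kappa/2$ and $\tau=\lceil ne^{-\ell/2}\rceil$. Then
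\[
\bQ(X_\tau\ge a+u)\ge e^{-C\ell u/\kappa}\,\bQ(X_\tau\ge a)\qquad\text{whenever }a\le a+u\le\kappa .
\]

Note that $4\tau_1\le\tau\le2ne^{-\ell/2}\le t$. Put
\[
m'=\min(m_1,\ m_*+2\ell m_1/\kappa),\qquad\delta=m'-m>0,\qquad\theta=\delta/m\le C\ell/\kappa .
\]
The choice of $m_*$ ensures that $\lambda(m')\ge e^\ell\lambda(m_*)$, whence $\tau\lambda(m')\ge e^{\ell/2}$. By~\eqref{jensen2}, Proposition~\ref{glue}(b) and $b\le D_{\tau_1}$,
\begin{equation}\label{boost}
K_\tau(m')\ge\tfrac12e^{\ell/2}-C\kappa .
\end{equation}
Under $\bQ$, the variable $G$ is independent of the rest and $\EQ e^{\delta G}\ge1$. So~\eqref{X}, \eqref{K} and~\eqref{ball} give
\[
\EQ e^{\theta X_\tau}\ge e^{-C\kappa}\Big(\bE\big[W_n^{m'}\,U_*^{-\delta}\,(1+M_{t-\tau})^{-\theta}\big]-1\Big).
\]
We condition on $\cG_t$ and then on $\cG_{t-\tau}$. By Jensen's inequality, \eqref{K} and~\eqref{ball},
\begin{gather*}
\bE\big[(W_n/W_t)^{m'}U_*^{-\delta}\mid\cG_t\big]\ge\exp\big(m'\bE\log W_{n-t}-\theta\log\bE U_*^m\big)\ge e^{-C\kappa},\\
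\bE\big[W_{t-\tau}^{m'}(1+M_{t-\tau})^{-\theta}\big]\ge\exp\big(m'\bE\log W_{t-\tau}-\theta\log(1+e^2)\big)\ge e^{-C\kappa}.
\end{gather*}
The middle factor $(W_t/W_{t-\tau})^{m'}$ is handled by~\eqref{jensen1} and~\eqref{boost}. Since $e^{\ell/2}\ge\kappa^{10}$, we obtain
\[
\EQ e^{\theta X_\tau}\ge\exp\big(\tfrac14e^{\ell/2}\big)>2e^{\theta\kappa}.
\]
The claim follows from Proposition~\ref{logconc} and Lemma~\ref{slope}.

\medskip
We now combine the three claims. For $\ell$ and $\tau$ as in Claim~3, Claim~1 gives $\bQ(|X_\tau-X_0|>1)\le e^{-\ell/3}$. Choose $c_1\in(0,1/4)$ so small that the factor in Claim~3 is at least $e^{-\ell/20}$ for $u=c_1\kappa+2$. If $a\le c_1\kappa$ and $\bQ(X_0\ge a)\ge e^{-\ell/20}$, then
\[
\bQ(X_0\ge a+c_1\kappa)\ge e^{-\ell/20}\big(e^{-\ell/20}-e^{-\ell/3}\big)-e^{-\ell/3}\ge e^{-4\ell/20}.
\]
Thus the level can be raised by $c_1\kappa$ at the price of multiplying $\ell$ by $4$.

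By Claim~2 we may start from $a=-C\kappa$ and $\ell=20\log\kappa$. The level exceeds $c_1\kappa$ after a number of steps that does not depend on $\kappa$. During these steps $\ell\le C\log\kappa\le\kappa/2$. Therefore
\[
\bQ(X_0\ge c_1\kappa)\ge\kappa^{-C},
\]
which contradicts the second part of Claim~2 for large $\kappa$.
\end{proof}

\section{Anti-concentration for arbitrary boundary conditions}

Let $\alpha=1/(20\gamma)$. Define $\widehat B_s(z)$ as $B_s(z)$, but keeping only the bridges with
\begin{equation}\label{tube}
\Big|\omega_k-\omega_0-\frac ks(\omega_s-\omega_0)\Big|\le s^2\qquad(0\le k\le s).
\end{equation}

\begin{proposition}\label{wegner}
Let $s$ be large and $h=s^\alpha$. Let $w$ be any finite nonzero measure on $\R^{2d}$ whose support has diameter at most $s^3$, and let $F=\log\int\widehat B_s\,dw$. Then for all $a\in\R$,
\[
\bP(|F-a|\le h)\le20s^{-\alpha}\,\bP(F>a)+Ce^{-h}.
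\]
\end{proposition}

\begin{proof}
We may assume that $w$ is a probability. Put $\eta=\exp(-s^{1/7})$. With probability at least $1-\eta$,
\begin{equation}\label{range}
\sup_{z\in\operatorname{supp}w}B_s(z)\le e^{s^{2/3}}\quad\text{and}\quad B_w\ge e^{-s^{2/3}} .
\end{equation}
For the first bound, cover the support by $Cs^{6d}$ unit cubes and reduce to their vertices by semiconvexity. Then apply Markov's inequality: by~\eqref{jensen2}, the moment of order $s^{-1/2}$ of $B_s$ is at most $C_\beta$. For the second, use $\bE\log B_w\ge-D_s$, \eqref{crude} and concentration.

Let $Y=\log B_w+G$, so that $\bP(Y\ge a)=\int\Pi_z(a)\,w(dz)$. Put $\Lambda=\exp(3s^{2/3})$, and call $z\in\operatorname{supp}w$ \emph{bad} if $\bE[B_s(z)/B_w]>\Lambda$. Since this expectation has integral $1$ against $w$, the bad set has $w$-measure at most $1/\Lambda$. By~\eqref{range},
\begin{equation}\label{bad}
\int_{\rm bad}\bE\Big[\frac{B_s(z)}{B_w}\Big]w(dz)\le\eta+e^{-s^{2/3}}\le2\eta .
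\end{equation}

Let $m=s^{-2\alpha}$, so that $s\lambda(m)\ge s^{9/10}$ by Theorem~\ref{doubling}. We need a lower bound on
\[
\int me^{ma}\Pi_z(a)\,da=\Gamma(1-m)\,\bE[B_s(z)B_w^{m-1}].
\]
Put $\psi(z)=\exp(-|z|/s^3)$ and $\Phi(z)=\int B_s(z')\psi(z'-z)\,dz'$. By semiconvexity, $B_w\le C\Phi(z)$ for all $z\in\operatorname{supp}w$. By stationarity, $J=\bE[B_s(z)\Phi(z)^{m-1}]$ does not depend on $z$. Since $\psi(z)\Phi(z)\le\Phi(0)$,
\[
J\int\psi^m=\bE\int B_s(z)\psi(z)\big(\psi(z)\Phi(z)\big)^{m-1}dz\ge\bE\Phi(0)^m\ge\bE B_s^m .
\]
With~\eqref{crude} this gives, for all $z\in\operatorname{supp}w$,
\[
\int me^{ma}\Pi_z(a)\,da\ge s^{-C}\exp(s^{9/10}).
\]

When $z$ is not bad, Proposition~\ref{logconc} and Lemma~\ref{slope} therefore apply to $\Pi_z$, with $\theta=m$ and $a_0=s^{4/5}$. Integrating in $z$ and using~\eqref{bad}, we get
\begin{equation}\label{haz}
\bP(a-5h\le Y<a)\le(e^{10mh}-1)\,\bP(Y\ge a)+2\eta
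\end{equation}
for $a\le a_0$. For $a>a_0$, the left side is at most $2\eta$ by~\eqref{range}, so~\eqref{haz} holds for all $a$.

Finally, $\bE[B_w-e^F]\le e^{-cs^3}$ by the Gaussian tail of the bridge. With~\eqref{range} and the tails of $G$, this shows that $|F-Y|\le h$ outside an event of probability $Ce^{-h}$. It remains to apply~\eqref{haz} at $a+3h$.
\end{proof}

\section{Proof of the main result}

\subsection*{At most $C/\eps$ cities}
Let $s=\lfloor n^{\eps/3}\rfloor$ and $h=s^\alpha$. We prove in the appendix that almost surely, for large $n$,
\begin{equation}\label{speed}
\mu_n\Big(\max_{k\le n}|\omega_k-\omega_{k-1}|>s\Big)\le e^{-s}.
\end{equation}
For $t<s$ we take $\mathcal C_{n,t}=\{0\}$.

Fix $t\in[s,n]$. Tile $\R^d$ by cubes $I_i$ of side $s^2$, and keep those which meet $\{|x|\le n^2\}$. There are at most $n^C$ of them. Let $A_i$ be the set of paths such that $\omega_t\in I_i$, $|\omega_t-\omega_{t-s}|\le s^2$, and the piece between times $t-s$ and $t$ satisfies~\eqref{tube}. Every path whose steps are at most $s$ belongs to some $A_i$.

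Condition on the $g_k$ with $k\notin(t-s,t)$, and discard the indices for which $\PP(A_i)=0$. Each $F_i=\log W_n(A_i)$ is then of the form treated in Proposition~\ref{wegner}. It depends only on the noise within distance $2s^2+1$ of $I_i$. Call two cubes \emph{far} if their distance exceeds $6s^2$. Pairwise far cubes give independent variables $F_i$. All probabilities in the next paragraph are conditional ones.

Let $\mathcal L=(\log n)^2$ and
\[
a_0=\inf\Big\{a:\ \sum_i\bP(F_i>a)\le\mathcal L\Big\}\in[-\infty,\infty).
\]
By Proposition~\ref{wegner}, for all real $a\ge a_0$,
\[
\sum_i\bP(|F_i-a|\le h)\le20s^{-\alpha}\mathcal L+n^Ce^{-h}\le s^{-\alpha/2}.
\]
In particular $\sum_i\bP(F_i\ge a_0)\le2\mathcal L$. If $a_0$ is finite, this sum is also at least $\mathcal L$. The cubes split into $C$ families of pairwise far cubes, so in all cases $\bP(\max F_i<a_0)\le e^{-c\mathcal L}$. Consider the event that there are pairwise far cubes, with indices $i_0,\dots,i_N$, such that
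\[
F_{i_0}=\max_iF_i\quad\text{and}\quad F_{i_j}\ge F_{i_0}-h\quad(1\le j\le N).
\]
Summing over the indices and conditioning on $F_{i_0}$, we bound its probability by
\[
e^{-c\mathcal L}+2\mathcal L\,s^{-\alpha N/2}.
\]

For $N=\lceil24/(\alpha\eps)\rceil$ and large $n$, this is at most $n^{-3}$. By the Borel--Cantelli lemma, almost surely for large $n$, the event occurs for no $t\in[s,n]$.

Among the cubes with $F_i\ge\max_jF_j-h$, choose a maximal pairwise far family that contains a maximizer. It has at most $N$ members, and we let $\mathcal C_{n,t}$ be the set of their centres. By maximality, every cube with $F_i\ge\max_jF_j-h$ lies within distance $Cs^2\le n^\eps$ of $\mathcal C_{n,t}$. Every other cube has $\mu_n(A_i)\le e^{-h}$. The paths excluded in part (i) thus have mass at most $n^Ce^{-h}+e^{-s}\le\exp(-n^{c\eps})$.\qed

\subsection*{At least $c/\eps$ cities}
Fix $k\ge2$. We may assume that $\eps\le1/16$. For large $n$ let $T=\lceil n^{3\eps}\rceil$, and choose $m$ with $\lambda(m)=1/T$. Then $T^{1/\gamma}\le1/m\le\beta\sqrt T$. We put
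\[
\ell=\log T,\quad s=\lfloor T\ell\rfloor,\quad s'=\lfloor T\ell^{3/2}\rfloor,\quad r^2=\frac{T\ell^{9/4}}m,\quad\Delta=\frac\ell{10m}.
\]
Note that $\sqrt T\le r\le s$.

By~\eqref{chen}, the function $m\mapsto\lambda(m)/m$ is convex. It vanishes at $0$, so $\lambda(m)/m^2$ is nondecreasing. Hence $\tilde m=m\ell^{-3/4}/2$ satisfies $(s+s')\lambda(\tilde m)\le1$. For $j\le s+s'$, Theorem~\ref{doubling} gives $D_j\le C/\tilde m$, and semiconvexity gives $\bE\sup_{[0,1]^d}(W_j^x)^{\tilde m}\le C$. Therefore
\begin{equation}\label{small}
D_j+\bE|\log W_j|+\bE\log^+\!\sup_{x\in[0,1]^d}W_j^x\le\frac C{\tilde m}=o(\Delta)\qquad(j\le s+s').
\end{equation}

Place in $[n,2n]$ consecutive blocks of length $s'+s$, starting at $n$. Their number $J$ is at least $n^{3/4}$. For a block $[u,v]$ put $t=u+s'$. Let $I_0$ be a unit cube of the integer grid that maximizes $\mu_u(\omega_u\in\cdot)$, and let $x_0$ be its centre. For $1\le i\le k$ let $I_i$ be the unit cube centred at $x_i=x_0+10\,i\,r\,e_1$. The block is \emph{good} if
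\[
\min_{1\le i\le k}W_t(\omega_t\in I_i)\ge e^{-\Delta}W_u,\quad W_t\le e^\Delta W_u,\quad\bP(W_v>e^\Delta W_u\mid\cG_t)\le\tfrac14 .
\]
This is a $\cG_t$-measurable event.

\medskip
\noindent{\bf Claim 4.} The expected proportion of good blocks tends to $1$.

\smallskip
By Jensen's inequality and~\eqref{small}, the negative parts of $\log(W_v/W_u)$ and $\log(W_v/W_t)$ have mean $o(\Delta)$. The sum over all blocks of $\bE\log(W_v/W_u)$ is at most $D_n$, which is $o(J)$ by~\eqref{crude}. So on average over the blocks, the positive parts of $\log(W_v/W_u)$ and $\log(W_t/W_u)$ have mean $o(\Delta)$. This takes care of the last two conditions.

By~\eqref{tail} and concentration, $\mu_u(\omega_u\in I_0)\ge n^{-3d}=e^{-o(\Delta)}$ with probability $1-o(1)$, uniformly over the blocks. Consider
\[
\Xi=\log\frac{W_t(\omega_u\in I_0,\ \omega_t\in I_i)}{W_u(\omega_u\in I_0)}.
\]
Jensen's inequality gives $\bE\,\Xi\ge-D_{s'}-Ck^2r^2/s'=-o(\Delta)$, and~\eqref{small} gives $\bE\,\Xi^+=o(\Delta)$. So $\bE|\Xi|=o(\Delta)$, which takes care of the first condition.

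\medskip
Write $\ball(x,\rho)$ for the closed ball. Let $A_i$ be the set of paths that stay in $\ball(x_i,4r)$ during $[t,v]$.

\medskip
\noindent{\bf Claim 5.} For a good block, with conditional probability at least $T^{-Ck}$ given $\cG_t$, we have $|\mu_v(A_i)-1/k|\le C/\ell$ for all $1\le i\le k$.

\smallskip
We work conditionally on $\cG_t$. Let $A_0$ be the set of paths that avoid all the balls $\ball(x_i,2r+1)$, $1\le i\le k$, during $[t,v]$. Let $A_*$ be the complement of $A_0\cup A_1\cup\dots\cup A_k$. By~\eqref{tail},
\begin{equation}\label{fast}
\bE\Big[W_s\Big(\max_{j\le s}|\omega_j|>r/4\Big)^m\Big]\le\exp(-c\ell^{5/4}),
\end{equation}
which is smaller than any power of $1/T$.

A path in $A_*$ moves more than $r/2$ away from $\omega_t$, and visits one of the balls. For the starting points with $|\omega_t-x_0|\le s^3$, we use semiconvexity and apply~\eqref{fast} at the vertices of $Cs^{3d}$ unit cubes. The other starting points contribute at most $e^{-s^4}$ to the mean of $W_v(A_*)/W_t$. Hence
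\begin{equation}\label{rest}
\bP(W_v(A_*)>W_t)\le\exp(-c\ell^{5/4}).
\end{equation}

Split the noises of the times in $(t,v]$ into their restrictions $\cN_i$ to $\ball(x_i,2r)$, $1\le i\le k$, and the remainder $\cN_0$. Then $W_v(A_0)$ is a function of $\cN_0$, and $F_i=\log W_v(A_i)$ is a function of $(\cN_0,\cN_i)$. Put $a=\log W_u+2\Delta$. As the block is good, the event
\[
\mathcal E=\big\{\bP(W_v\le e^\Delta W_u\mid\cN_0)\ge\tfrac12\big\}
\]
has probability at least $1/2$. On $\mathcal E$,
\begin{equation}\label{below}
W_v(A_0)\le e^{a-\Delta},\qquad\bP(F_i\le a\mid\cN_0)\ge\tfrac12 .
\end{equation}

Next we raise $F_i$ using $\cN_i$ alone. Proposition~\ref{glue}(b) with $\tau=T$, \eqref{jensen2} and Theorem~\ref{doubling} give
\[
\bE W_s^m\ge2e^{\ell/2},\qquad\bE W_s^{2m}\le e^{s\lambda(2m)}\le T^C .
\]
By the Paley--Zygmund inequality, $\bP(W_s\ge e^{5\Delta})\ge T^{-C}$. Let $A_i'$ be the set of paths that stay in $\ball(x_i,r)$ during $(t,v]$, and let $\bar x$ be the mean of $\omega_t$ under $\mu_t(\cdot\mid\omega_t\in I_i)$. By semiconvexity,
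\[
e^{F_i}\ge c\,W_t(\omega_t\in I_i)\,W^{\bar x}_{t,v}(A_i').
\]
The last factor depends only on $\cN_i$. By~\eqref{fast}, it exceeds $e^{5\Delta}-1$ with probability at least $T^{-C}$. Thus
\begin{equation}\label{above}
\bP(F_i\ge a+1\mid\cN_0)\ge T^{-C}.
\end{equation}

Apply the Poincar\'e inequality in $\cN_i$ to $F_i$ truncated at the levels $a$ and $a+1/\ell$. On $\mathcal E$, by~\eqref{below} and~\eqref{above},
\[
\beta^2s\;\bP(a\le F_i\le a+1/\ell\mid\cN_0)\ge\tfrac12\ell^{-2}\,T^{-C}.
\]
The $F_i$ are independent given $\cN_0$. So with probability at least $T^{-Ck}$, the event $\mathcal E$ holds and all the $F_i$ lie in $[a,a+1/\ell]$. By~\eqref{rest}, we may also require $W_v(A_*)\le W_t\le e^{a-\Delta}$. As $A_1,\dots,A_k$ are disjoint, the claim follows.

\medskip
If $k\le c/\eps$ with $c$ small enough, then $T^{-Ck}\ge n^{-1/2}$. The probability that at least $J/2$ blocks are good, and that the event of Claim~5 fails in all of them, is at most $(1-n^{-1/2})^{J/2}\to0$. By Claim~4, with probability tending to $1$ that event occurs for some $v\in[n,2n]$. By Fatou's lemma it almost surely occurs for infinitely many $n$. The balls $\ball(x_i,4r)$ are at mutual distances at least $2r>2v^\eps$, which proves part (ii).\qed

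\section*{Appendix}

We prove~\eqref{speed}. Almost surely, for large $n$, we have $|g_k(x)|\le\log n$ for all $k\le n$ and $|x|\le n^2$. Let $\bar\mu_n$ be the polymer measure of the environment truncated everywhere at $\pm\log n$. The paths that leave $\ball(0,n^2)$ have $\PP$-probability at most $e^{-cn^3}$. By Markov's inequality and the Borel--Cantelli lemma, their contribution to $\E e^{\beta H_n}$ is eventually at most $e^{-n^2}$, for both environments. The other paths contribute at least $\frac12e^{-\beta n\log n}$. So $\mu_n$ and $\bar\mu_n$ are eventually within $e^{-n}$ in total variation.

For an interval $I=[i,j]$ of length $l=j-i$, let $v(I)=(\omega_j-\omega_i)/l$. If $l\ge2$, split $I$ into two halves whose lengths differ by at most $1$, and let $I'$ be one of them. Under the Gaussian bridge on $I$, the coordinates of $v(I')-v(I)$ are centred Gaussians of variance at most $2/l$. Under $\bar\mu_n$, given $\omega_i$ and $\omega_j$, the path on $I$ has density at most $e^{2\beta l\log n}$ with respect to this bridge. Hence
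\[
\bar\mu_n\big(|v(I')-v(I)|>s^{3/4}\big)\le2d\exp\Big(l\Big(2\beta\log n-\frac{s^{3/2}}{4d}\Big)\Big)\le\exp(-cs^{3/2}).
\]
The same bound holds for $|v([0,n])|$. Splitting $[0,n]$ repeatedly produces at most $2n$ intervals, and reaches every single step in at most $C\log n$ generations. Outside a set of $\bar\mu_n$-measure $2n\exp(-cs^{3/2})$, all steps are therefore at most $Cs^{3/4}\log n\le s$.

\end{document}
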